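# Euler hydrodynamics beyond shocks for conservative spin systems with nonconvex flux

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study one-dimensional systems of bounded spins with one conservation law, finite-range rates and an invariant Gibbs measure. We assume neither attractiveness nor convexity of the flux, and we add no artificial viscosity. We prove the two-blocks estimate in the Euler scaling. For all data and all times, every limit of the density is then a weak solution that satisfies the thermodynamic entropy inequality, and the Jensen–Varadhan upper bound holds. Away from the finitely many inflection points of the flux, the density converges to Kruzhkov's solution as long as its shocks stay below a fixed amplitude. For data of small oscillation this covers all times. The main tool is an estimate on the motion of the extrema of the height function.

## 1. Introduction and main results

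Let $S=\{0,\dots,K\}$ and fix $R\ge2$. For $\eta\in S^{\mathbb Z}$, the word in window $b$ is $\eta|_b:=(\eta_{b+1},\dots,\eta_{b+R})$. In every window the word $a$ is replaced by $a'$ at rate $c(a,a')$. This rate vanishes unless $a,a'$ are different words with the same sum. The generator is
$$\mathcal L=\sum_b\mathcal L_b,\qquad \mathcal L_bF(\eta)=\sum_{a'}c(\eta|_b,a')\big(F(\eta^{b,a'})-F(\eta)\big).$$
We make the following assumptions.

**(A1)** There is $R_0$ with the following property. If $\eta'$ arises from $\eta$ by moving one unit from site $0$ to site $1$, then the two are joined by a chain of transitions of positive rate, or reversals of these, in windows contained in $[-R_0,R_0]$.

**(A2)** For some $r\ge1$ and $U:S^{r+1}\to\mathbb R$, the Gibbs measure of $H(\eta)=\sum_iU(\eta_{i-r},\dots,\eta_i)$ is invariant.

Let $\mu_u$ be the Gibbs measure of $H-\lambda\sum_i\eta_i$ with mean spin $u$. Let $s^*(\lambda)$ be the pressure and $s(u)$ its Legendre transform, so that $\lambda=s'(u)$. The flux is
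$$j(u):=\mu_u\big(J(\eta|_0)\big),\qquad J(a):=\sum_{a'}c(a,a')\sum_{k=1}^Rk\,(a_k'-a_k).$$
It is analytic on $[0,K]$ and vanishes at both endpoints (see the Appendix). We consider driven systems:

**(A3)** The flux $j$ is not identically zero.

Hence $j''$ has only finitely many zeros. The entropy flux $q$ is defined by $q'=s'j'$. A standard example is the Katz–Lebowitz–Spohn model [KLS], whose flux has two maxima when the repulsion is strong [PS].

The height function satisfies $h_i-h_{i-1}=\eta_i$, and a transition changes it only inside its window. We set
$$h^N(t,x):=\frac1Nh_{\lfloor Nx\rfloor}(Nt),\qquad \eta^n(t,x):=\frac1n\sum_{i=1}^n\eta_{\lfloor Nx\rfloor+i}(Nt),\qquad O_L:=(0,L)\times(-L,L).$$
The expected limit equations are
$$h_t+j(h_x)=0,\qquad u_t+j(u)_x=0\quad\text{for }u=h_x.\tag{1}$$
We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of the scale parameters. Subscripts on constants indicate further dependences.

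The two classical results on (1) are the following.

**Theorem 1.1** (Rezakhanlou [R]; Bahadoran, Guiol, Ravishankar and Saada [BGRS]). *For attractive misanthrope processes with irreducible finite-range jumps, the density converges to the entropy solution of (1) for all times.*

**Theorem 1.2** (Yau's method [Y]; see [KL, Chapter 6]). *Starting from local equilibrium, the density converges without attractiveness, as long as the solution of (1) is smooth.*

For nonattractive systems after the first shock, Fritz [F] and Fritz and Tóth [FT] developed a stochastic version of compensated compactness. It requires changing the model: the symmetric part of the generator is accelerated by a factor much larger than $\sqrt N$. For fixed rates, the problem is recorded as open in [S].

The threshold $\sqrt N$ comes from the logarithmic Sobolev inequality for canonical ensembles. This inequality is due to Lu and Yau [LY] for discrete spins, and was carried to super-quadratic single-site potentials by Menz and Otto [MO]. It equilibrates a block of length $n$ in time $n^2$. This suffices in the diffusive scaling [GOVW], but at time $N$ it reaches only $n\ll\sqrt N$. What is missing in the Euler scaling is therefore the two-blocks estimate of [GPV]. Our first result supplies it.

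**Theorem 1.3** (Two-blocks estimate). *For every $L$,*
$$\lim_{n\to\infty,\ \xi\to0}\ \limsup_{N\to\infty}\ \sup\ \mathbb E\int_{O_L}\big|\eta^n-\eta^{\lceil\xi N\rceil}\big|\,dt\,dx=0,$$
*where the supremum is over all initial states.*

For a continuous function $h$ on $[0,\infty)\times\mathbb R$, and with the same supremum, let
$$\alpha_L(h):=-\lim_{\delta\to0}\limsup_{N\to\infty}\frac1N\log\sup\mathbb P\Big(\sup_{\overline{O}_L}|h^N-h|\le\delta\Big).$$

**Theorem 1.4** (Weak solutions and the second law). *Suppose $\alpha_L(h)<\infty$. Then $h$ is Lipschitz in $O_L$, $u:=h_x$ takes values in $[0,K]$, and $h_t+j(u)=0$ almost everywhere. Moreover,*
$$-\int\big(\chi_t\,s(u)+\chi_x\,q(u)\big)\le\alpha_L(h)\qquad\text{for all }\chi\in C_c^\infty(O_L),\ 0\le\chi\le1.$$

We call $h$ *admissible* if $\alpha_L(h)=0$ for all $L$. If $h^N(0,0)$ is bounded, the laws of $h^N$ are tight by Lemma A.4, and every limit law is supported on admissible functions. Thus every limit of the density is a weak solution of (1) with nonnegative *dissipation measure*
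$$\mathfrak m:=-\big(s(u)_t+q(u)_x\big)\ge0.$$
For the totally asymmetric simple exclusion process, the bound of Theorem 1.4 is due to Jensen [J] and Varadhan [Var]; see [QT] for the full large deviation principle.

For a nonconvex flux, one entropy inequality does not determine the solution [LF]. Restricting the data does not help directly, because a nonattractive system has no microscopic maximum principle. We prove a macroscopic one and obtain our main result.

**Theorem 1.5** (Hydrodynamic limit). *Let $\mathcal C\subset(0,K)$ be a compact interval on which $j''\ne0$. There is $\varepsilon_*>0$, depending only on the model and on $\mathcal C$, with the following property.*

*Let the deterministic initial heights $h^N(0,\cdot)$ converge locally uniformly to $h_0$, with $u_0:=h_0'\in\mathcal C$ almost everywhere. Let $\bar h$ be the viscosity solution and $\bar u=\bar h_x$ the entropy solution of (1). Assume that every point of $[0,T]\times\mathbb R$ has a neighborhood in which the essential oscillation of $\bar u$ is less than $\varepsilon_*$. Then for all $L,\delta>0$ there is $c>0$ such that, for large $N$,*
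$$\mathbb P\Big(\sup_{[0,T]\times[-L,L]}|h^N-\bar h|>\delta\Big)\le e^{-cN}.$$
*In particular, if $\operatorname{osc}u_0<\varepsilon_*$, the density converges to the entropy solution for all times.*

**Remark 1.6.** Some restriction on the data is unavoidable. Let $K=1$ and $\sigma_i=\eta_{i-1}+\eta_{i+2}-\frac12$. Let particles jump from $i$ to $i+1$ at rate $\frac1{64}+(\sigma_i)_+$, and back at rate $\frac1{64}+(\sigma_i)_-$. Since $\sigma_i(\eta_{i+1}-\eta_i)$ is a discrete gradient, the Bernoulli measures are invariant, and $j(u)=u(1-u)(2u-\frac12)$. For $u_0=1_{x>0}$, the entropy solution contains a shock from $\frac18$ to $1$ with speed $\frac1{32}$. But the rightmost hole advances only at rate $\frac1{64}$.

We do not treat unbounded spins, systems of conservation laws, or the selection of shocks near inflection points.

The proofs start from a simple observation. At a local maximum of $h_i-pi$, the density must be close to $p$, unless local equilibrium fails there. So the maximum changes at rate $-j(p)$, unless entropy is dissipated. A soft maximum, reminiscent of the microscopic Hopf–Cole transform [G], makes this precise. Where nothing is dissipated, the height is therefore a viscosity solution both forward and backward in time, and hence nearly affine. A deviation from a plane on a space-time square of side $w$ thus costs entropy of order $w$. Only $O(N)$ is available, and the resulting bound can be summed over all scales. Functional inequalities are needed only on blocks of fixed size.

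Sections 2, 3 and 4 contain the proofs of Theorems 1.3, 1.4 and 1.5. Each gives the main argument first and the auxiliary proofs afterwards. Standard facts are collected in the Appendix.

## 2. The two-blocks estimate

### 2.1. Proof of Theorem 1.3

By adding $r$ idle sites on both sides of each window, we may assume that transitions keep the first $r$ and the last $r$ letters. By Lemma A.4, we may work on a segment $V=\mathbb Z\cap(-L'N,L'N]$ with $L'$ large, using only the windows contained in $V$. The height at the left end is then constant, so all heights are functions of $\eta$.

Let $\nu=e^{-H}$, where $H$ now contains only the terms supported in $V$. For a probability $Q$ on $S^V$, put $f=(Q/\nu)^{1/2}$ and
$$D_b(Q):=\frac12\sum_{\eta,a'}\nu(\eta)\,c(\eta|_b,a')\big(f(\eta^{b,a'})-f(\eta)\big)^2,\qquad D:=\sum_bD_b.$$
With the discrete gradient $A_b=g_{b+1}-g_b$ of Lemma A.2, we have
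$$\langle f,\mathcal L_bf\rangle_\nu=\tfrac12Q(A_b)-D_b(Q),\qquad\text{hence}\qquad\langle f,\mathcal Lf\rangle_\nu\le C-D(Q).\tag{2}$$

For an interval $\Lambda$ of $n$ sites away from the ends of $V$, let $\Gamma_\Lambda$ be the conditional $\nu$-expectation given the spins outside $\Lambda$ and the sum inside. Any two words with the same sum are joined by nearest-neighbor transfers. So (A1) and the Cauchy–Schwarz inequality along chains give
$$\|f-\Gamma_\Lambda f\|^2_{L^2(\nu)}\le C_n\sum_{\operatorname{dist}(b,\Lambda)\le R_0+1}D_b(Q).\tag{3}$$

**Definition 2.1.** Let $g(t,x)$ be a function and $B=[t,t+w)\times[x,x+w)$ a square. We call $B$ *$\varepsilon$-flat* if, on the concentric square $3B$, the function $g$ is defined and lies within $\varepsilon w$ of a *plane* $px-j(p)t+\text{const}$ with $p\in[0,K]$. We put
$$u_B:=\frac1{w^2}\int_t^{t+w}\!\!\big(g(t',x+w)-g(t',x)\big)dt',\qquad j_B:=-\frac1{w^2}\int_x^{x+w}\!\!\big(g(t+w,x')-g(t,x')\big)dx'.$$

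In this section $g(t,x)=h_{\lfloor x\rfloor}(t)$. A *dyadic square* has a side $w$ that is a power of $2$, and corners in $w\mathbb Z^2$. The theorem follows from two statements.

**Proposition 2.2** (Counting nonflat squares). *Let $\mathbb Q$ be a law with relative entropy $\operatorname{Ent}(\mathbb Q|\mathbb P)\le AN$. For $w\le N$, the expected number under $\mathbb Q$ of dyadic squares of side $w$ that meet $NO_L$ and are not $\varepsilon$-flat is at most*
$$C_{\varepsilon,A,L,L'}\Big(\frac Nw+\frac{N^2}{w^3}\Big).$$

**Lemma 2.3** (No drift across scales). *Subdivide a square $B$ dyadically, and let $B_l(z)$ be the subsquare of side $l$ containing $z$. Consider the points $z$ such that all $B_w(z)$ with $w\ge l$ are $\varepsilon$-flat, but $|u_{B_l(z)}-u_B|>\vartheta$. Their area is at most $C_\vartheta\,\varepsilon|B|$. For Lipschitz $g$ with $0\le g_x\le K$, this also holds with $l=0$ and $g_x(z)$ in place of $u_{B_l(z)}$.*

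*Proof of Theorem 1.3.* Let $l$ and $W$ be the powers of $2$ with $l/2<n\le l$ and $W/2<\lceil\xi N\rceil\le W$. By Proposition 2.2, the points $z\in O_L$ for which $Nz$ lies in a nonflat dyadic square of side between $l$ and $W$ have expected area at most
$$C_\varepsilon\sum_{l\le w\le W}\Big(\frac wN+\frac1w\Big)\le C_\varepsilon\Big(\xi+\frac1n\Big)+o(1).$$
At all other points, $\eta^n$ and $\eta^{\lceil\xi N\rceil}$ are within $C\varepsilon$ of $u_{B_l(Nz)}$ and $u_{B_W(Nz)}$, respectively. Lemma 2.3 gives
$$\limsup_{N\to\infty}\mathbb E_{\mathbb Q}\int_{O_L}\big|\eta^n-\eta^{\lceil\xi N\rceil}\big|\le C\vartheta+C_\vartheta\varepsilon+C_\varepsilon\Big(\xi+\frac1n\Big)\tag{4}$$
for every $\mathbb Q$ as in Proposition 2.2. Take $\mathbb Q=\mathbb P$. Let first $\xi\to0$ and $n\to\infty$, then $\varepsilon\to0$, and then $\vartheta\to0$. ∎

To prove Proposition 2.2, we test flatness on extrema.

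**Definition 2.4.** A *test* consists of $\sigma=\pm1$, $p\in[0,K]$, $\delta\in(0,1)$ and a rectangle $Y=[t_1,t_2]\times[x_0-\rho,x_0+\rho]$. Put $\zeta(x)=px+\sigma\delta|x-x_0|$ and
$$M(t):=\sup_{|x-x_0|\le\rho}\sigma\big(g(t,x)-\zeta(x)\big).$$
Let $M^\partial(t)$ be the same supremum over $\rho/2\le|x-x_0|\le\rho$. The *margin* of $g$ is $\inf_{[t_1,t_2]}(M-M^\partial)$. Its *defect* is $|M(t_2)-M(t_1)+\sigma j(p)(t_2-t_1)|$.

The next lemma is the central estimate of the article. The constants in it, and in Lemma 2.6, do not depend on $V$.

**Lemma 2.5** (Soft maximum). *There is $C_1$, and for each $\delta\in(0,1)$ there are $\theta>0$, $n$ and $C_\delta$, with the following property. Let $I$ be an interval whose $R$-neighborhood lies in $V$. Let $\sigma=\pm1$, $p\in[0,K]$ and $|\zeta_{i+1}-\zeta_i-p|\le\delta$ on $I$. Put*
$$G:=\frac1\theta\log\sum_{i\in I}e^{\sigma\theta(h_i-\zeta_i)},\qquad\omega_i:=e^{\sigma\theta(h_i-\zeta_i)-\theta G}.$$
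*Let $\beta$ be the sum of the $\omega_i$ over the sites within distance $3n$ of the ends of $I$. Then for every $Q$ and $|\gamma|\le1$,*
$$Q\big(|\mathcal LG+\sigma j(p)|\big)\le C_1\delta+C_1Q(\beta)+C_\delta\sum_{b\in I}D_b(Q),\tag{5}$$
$$e^{-\gamma G}\mathcal Le^{\gamma G}\le\gamma\mathcal LG+C_1\gamma^2.\tag{6}$$

**Lemma 2.6** (Rigidity). *Let $g$ be Lipschitz on an open set, with $0\le g_x\le K$. Suppose that every test in this set with rational parameters and positive margin has defect at most $C\delta(t_2-t_1)$.*

*(i) At every local extremum of $g-\psi$ with $\psi\in C^1$, one has $\psi_t+j(\psi_x)=0$.*

*(ii) If the open set is $\mathbb R^2$, then $g$ is a plane.*

*(iii) Let $C_0$ be as in Lemma A.4. For each $\varepsilon>0$ there are an integer $k$ and a finite set $\mathcal T$ of tests inside $(1-k,k-1)^2$ with the following property. Let $g$ be any function on $[-k,k]^2$ that is not within $\varepsilon$ of a plane on $[-1,2]^2$, and that satisfies, for $x\le x'$,*
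$$-\tfrac1k\le g(t,x')-g(t,x)\le K(x'-x)+\tfrac1k,\qquad|g(t',x)-g(t,x)|\le C_0|t'-t|+\tfrac1k.\tag{7}$$
*Then $g$ fails a test in $\mathcal T$, in the sense that the margin is at least $1/k$ and the defect is at least $(C_1+3)\delta(t_2-t_1)$.*

*Proof of Proposition 2.2.* Take $k$ and $\mathcal T$ from Lemma 2.6(iii). We may assume that $w$ is large. For a square $B$ with lower left corner $(t,i)$, put
$$B^*:=(t,i)+[-kw,kw]^2,\qquad g^B(\tau,y):=w^{-1}h_{i+\lfloor wy\rfloor}(t+w\tau).$$
We discard the $O(N/w)$ squares with $B^*\not\subset NO_L$. We split the others into a bounded number of classes, so that the boxes $B^*$ in a class are at mutual distance at least $w$. Fix a class. It has $m\lesssim N^2/w^2$ elements.

By Lemma A.4(i), $g^B$ satisfies (7) outside an event of probability $e^{-cw}$, and these events are independent. If $Z$ counts those that occur, then $\mathbb Ee^{cwZ}\le2^m$. The entropy inequality gives $\mathbb E_{\mathbb Q}Z\lesssim(N+m)/w$.

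Rescale a test in $\mathcal T$ to $B$. This gives an interval $I$, a function $\zeta$ and a time interval $[\tau_1,\tau_2]$ of length $w(t_2-t_1)$. With $G$ and $\beta$ from Lemma 2.5, let $X=X'+X''$, where for a common choice of sign
$$X':=\pm\Big(G(\tau_2)-G(\tau_1)-\int_{\tau_1}^{\tau_2}\mathcal LG\Big)-\delta(\tau_2-\tau_1),$$
$$X'':=\int_{\tau_1}^{\tau_2}\Big(\pm\big(\mathcal LG+\sigma j(p)\big)-C_1\beta-C_1\delta\Big).$$
The soft maximum differs from the maximum by $O(\log w)$. If the margin is at least $1/k$, then $\beta$ is exponentially small in $w$. So if $g^B$ fails the test, then $X\ge\delta(\tau_2-\tau_1)\ge cw$ for one of the signs.

Assign to each $B$ either a test and a sign, or the value $X_B=X'_B=X''_B=0$. Let $\gamma>0$ be small, depending only on $\mathcal T$. No transition affects two soft maxima that are in use at the same time. Hence (6) and the exponential martingale give
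$$\mathbb E\exp\Big(2\gamma\sum_BX'_B\Big)\le1.$$
Next, $2\gamma\sum_BX_B''=\int_0^{NL}\mathcal W_\tau(\eta(\tau))\,d\tau$, where $Q(\mathcal W_\tau)\le D(Q)$ for all $Q$ by (5). By (2), the symmetric part of $\mathcal L+\mathcal W_\tau$ in $L^2(\nu)$ is bounded above by a constant. Since $e^{-CN}\le\nu\le e^{CN}$, the Feynman–Kac formula gives, for every initial state,
$$\mathbb E\exp\Big(2\gamma\sum_BX''_B\Big)\le e^{CN}.$$
We apply the Cauchy–Schwarz inequality and sum over all assignments:
$$\mathbb E\exp\Big(\gamma\sum_B\max X_B\Big)\le e^{CN}(2|\mathcal T|+1)^m.$$
Here $\max X_B\ge0$ is the maximum over the choices for $B$. By the entropy inequality, the expected number under $\mathbb Q$ of squares that fail a test is $\lesssim(N+m)/w$. Lemma 2.6(iii) completes the proof. ∎

### 2.2. Proof of auxiliary results

*Proof of Lemma 2.5.* A transition in window $b$ changes only the heights in that window, each by at most $KR$. Moreover $\sum_i\mathcal L_bh_i=-J_b$, where $J_b:=J(\eta|_b)$. For $\theta\le1$ we have $\omega_{i+1}/\omega_i=1+O(\theta)$ and $\sum_i\omega_i=1$. Taylor expansion gives (6) and
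$$\sigma\mathcal LG=-\sum_{b\in I}\omega_bJ_b+O(\theta+\beta).$$
We put $\theta=m/n$. We will choose first $m$ large, then $\xi>0$ small, and finally $n$ large, in particular so large that $\theta\le\delta$.

Split $I$ into consecutive blocks $\Lambda_k$ of $n$ sites and a remainder. The remainder and the first two and last two blocks contribute $O(\beta)$. For any other block, let $\Lambda_k^*=\Lambda_{k-1}\cup\Lambda_k\cup\Lambda_{k+1}$, with mean spin $u_k$. We call $\Lambda_k$ *good* if $\eta$ is $\xi$-regular on $\Lambda_k^*$ in the sense of Lemma A.3.

On a good block, the partial sums of $J_b-j(u_k)$ are $O(\xi n)$. Summation by parts gives
$$\Big|\sum_{b\in\Lambda_k}\omega_b\big(J_b-j(u_k)\big)\Big|\le C\xi e^{Cm}\,\omega(\Lambda_k)\le\delta\,\omega(\Lambda_k).$$
Suppose in addition that $|u_k-p|>2\delta$. By regularity, a shift by $n$ sites in a suitable direction increases $\sigma(h_i-\zeta_i)$ by at least $n\delta/2$, for every $i\in\Lambda_k$. Therefore
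$$\omega(\Lambda_k)\le e^{-m\delta/2}\big(\omega(\Lambda_{k-1})+\omega(\Lambda_{k+1})\big).$$
These blocks have total weight at most $2e^{-m\delta/2}\le\delta$. Since $j$ is Lipschitz, we conclude that
$$|\mathcal LG+\sigma j(p)|\le C\Big(\delta+\beta+\sum_k\omega(\Lambda_k)1_{\{\Lambda_k\text{ bad}\}}\Big),$$
with $C$ independent of $\delta$.

Let $\Gamma=\Gamma_{\Lambda_k^*}$. On each fiber of this conditional expectation, $\omega(\Lambda_k)$ varies by a factor of at most $e^{Cm}$. By Lemma A.3, the conditional probability that $\Lambda_k$ is bad is at most $\epsilon_n$, where $\epsilon_n\to0$. We use $f^2\le2(\Gamma f)^2+2(f-\Gamma f)^2$, $(\Gamma f)^2\le\Gamma(f^2)$ and $\omega(\Lambda_k)\le1$ to get
$$Q\big(\omega(\Lambda_k)1_{\{\Lambda_k\text{ bad}\}}\big)\le2e^{Cm}\epsilon_n\,Q\big(\omega(\Lambda_k)\big)+2\|f-\Gamma f\|^2_{L^2(\nu)}.$$
Choose $n$ with $2e^{Cm}\epsilon_n\le\delta$, sum over $k$ and apply (3). ∎

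*Proof of Lemma 2.6.* (i) By continuity, the hypothesis extends to tests with real parameters. Suppose $\sigma(g-\psi)$ has a local maximum at the origin, where $g=\psi=0$. Then $p:=\psi_x(0)\in[0,K]$. Take $x_0=0$. For $|t|\le c\delta\rho$, as $\rho\to0$,
$$-C|t|\le M(t)\le\sigma\psi_t(0)\,t+o(\rho),\qquad M^\partial(t)\le C|t|-\tfrac12\delta\rho+o(\rho).$$
The margin is thus positive if $c$ is small. The bound on the defect gives
$$\sigma\big(\psi_t(0)+j(p)\big)t\ge-C\delta|t|-o(\rho)\qquad\text{for }t=\pm c\delta\rho.$$
Let $\rho\to0$ and then $\delta\to0$.

(ii) We use the kinetic argument of [LPT, DOW1]. By (i), $g$ is a viscosity solution both forward and backward in time. By Lemma A.5, $u=g_x$ satisfies Kruzhkov's inequalities in both directions. Hence, for all $v$,
$$\partial_t(u-v)_++\partial_x\big[1_{u>v}\,(j(u)-j(v))\big]=0.$$
Taking the right derivative in $v$ gives $(\partial_t+j'(v)\partial_x)1_{u>v}=0$. Up to a null set, $\{u>v\}$ is therefore a union of lines of speed $j'(v)$.

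Suppose $u$ is not constant. Pick $v<v'$ strictly between its essential infimum and supremum, with $j'(v)\ne j'(v')$. The sets $\{u\le v\}$ and $\{u>v'\}$ have positive measure and consist of lines of different speeds. They must intersect in positive measure, which is absurd. So $u$ is constant, and $g_t=-j(u)$.

(iii) Let $\mathcal T_k$ be finite sets of rational tests inside $(1-k,k-1)^2$ that increase to the set of all rational tests. Suppose there is a counterexample $g_k$ for every large $k$, normalized by $g_k(0)=0$. By (7), a subsequence converges locally uniformly to a Lipschitz function on $\mathbb R^2$. Margins and defects are continuous under this convergence. By (ii), the limit is a plane, which is a contradiction. ∎

*Proof of Lemma 2.3.* We may assume that $B$ is flat. Choose $z$ uniformly in $B$, and let $B^{(k)}$ be the subsquare of generation $k$ containing $z$. Then $(u_k,j_k):=(u_{B^{(k)}},j_{B^{(k)}})$ is a martingale. Stop it at the first square that is not flat or has side $l$. Flatness of a square controls the averages over its children, so the stopped martingale satisfies
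$$|u_{k+1}-u_k|+|j_k-j(u_k)|\le C\varepsilon.$$

Pick finitely many points $v$ with $j''(v)\ne0$ such that every subinterval of $[0,K]$ of length $\vartheta/2$ contains one. Pick $\rho<\vartheta/4$ such that $|j''|\ge c_\vartheta$ within distance $2\rho$ of each of them. We may assume $C\varepsilon<\rho/2$.

For one such $v$, let $\tau$ be the first $k$ with $|u_k-v|\le C\varepsilon$, and $\tau'$ the first later $k$ with $|u_k-v|\ge\rho$. Both are capped at the final time. Optional stopping gives
$$E\big[j(u_{\tau'})-j(u_\tau)-j'(u_\tau)(u_{\tau'}-u_\tau)\big]=O(\varepsilon).$$
The integrand has a fixed sign, and its modulus is at least $\frac12c_\vartheta(u_{\tau'}-u_\tau)^2$. So the probability of approaching $v$ and then leaving its $\rho$-neighborhood is at most $C_\vartheta\varepsilon$. A path with total displacement larger than $\vartheta$ does this for some $v$. The case $l=0$ follows from Lebesgue differentiation and Fatou's lemma. ∎

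## 3. The local second law

### 3.1. Proof of Theorem 1.4

Let $\alpha=\alpha_L(h)<\infty$. Along a sequence $N\to\infty$, there are initial states and $\delta_N\to0$ such that the events $\mathcal A_N=\{\sup_{\overline O_L}|h^N-h|\le\delta_N\}$ have probability at least $e^{-\alpha N-o(N)}$. By Lemma A.4(ii), the same holds on the segment $V$ if $L'$ is large. With probability $\frac12$, we replace the initial configuration by a uniform one, keeping the height at the left end. Let $\mathbb P$ be the resulting law, and define
$$d\mathbb Q\propto\big(1_{\mathcal A_N}+e^{-N^2}\big)\,d\mathbb P.$$
Then $\operatorname{Ent}(\mathbb Q|\mathbb P)\le\alpha N+o(N)$ and $\mathbb Q(\mathcal A_N)\to1$. The law $Q_t$ of $\eta(Nt)$ under $\mathbb Q$ is strictly positive and Lipschitz in $t$. Clearly $u=h_x\in[0,K]$, and (4) gives
$$\lim_{n\to\infty}\limsup_{N\to\infty}\ \mathbb E_{\mathbb Q}\int_{O_L}|\eta^n-u|=0.\tag{8}$$

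Let $F_t(\eta)$ be Lipschitz in $t$. The entropy inequality, applied to the exponential martingale of $F$, gives
$$Q_{t_2}(F_{t_2})-Q_{t_1}(F_{t_1})-\int_{t_1}^{t_2}Q_t\big(\partial_tF+Ne^{-F}\mathcal Le^F\big)\,dt\le\alpha N+o(N).\tag{9}$$
For $F_t=\frac12\log(Q_t/\nu)$, we have $Q_t(\partial_tF)=0$ and $|Q_t(F_t)|\lesssim N$. So (2) and (9) yield
$$\int_0^LD(Q_t)\,dt\lesssim1.\tag{10}$$

We need local equilibrium also for conditional laws. Let $\mathsf w_b=(\eta_{b-r+1},\dots,\eta_b)$, and let $\mathsf p_b$ be the law of $\eta|_b$ under $Q_t$ given all spins $\eta_i$ with $i\le b$. Under $\mu_u$, this conditional law depends only on $\mathsf w_b$; we denote it by $\pi_u^R(\cdot|\mathsf w_b)$.

**Lemma 3.1.** *Let $\Psi(t,x,\mathsf w,\mathsf p)$ be continuous, with compact support in $O_L$ in the variables $(t,x)$. Then*
$$\frac1N\sum_b\int Q_t\Big(\Psi\big(t,\tfrac bN,\mathsf w_b,\mathsf p_b\big)\Big)dt\ \longrightarrow\ \int_{O_L}\mu_{u(t,x)}\Big(\Psi\big(t,x,\mathsf w_0,\pi^R_{u(t,x)}(\cdot|\mathsf w_0)\big)\Big).$$

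The next lemma localizes the entropy balance. Reading the macroscopic entropy and its flux off microscopic entropies goes back to Kosygina [Ko], Jensen [J] and Varadhan [Var].

**Lemma 3.2.** *Let $\kappa\in(0,\frac14)$ and $\chi\in C_c^\infty(O_L)$ with $0\le\chi\le1-2\kappa$. Then*
$$-\int\big(\chi_ts(u)+\chi_xq(u)\big)\le\alpha+C\kappa,$$
*with $C$ independent of $\kappa$ and $\chi$. Suppose moreover that $\chi=\frac12-\kappa$ near $[t_1,t_2]\times[x_1,x_2]$. Then one may add to the left side*
$$\limsup_{N\to\infty}\int_{t_1}^{t_2}\sum_{b\in I}D_b(Q_t')\,dt.\tag{11}$$
*Here $I=\mathbb Z\cap[Nx_1,Nx_2]$, and $Q'_t$ is the marginal of $Q_t$ on the segment $V'=V\cap(-\infty,\max I+R]$.*

*Proof of Theorem 1.4.* For $\chi\in C_c^\infty(O_L)$, take $F=\frac1N\sum_i\chi(t,\frac iN)h_i$. Then
$$e^{-F}\mathcal Le^F=-\frac1N\sum_b\chi\big(t,\tfrac bN\big)J_b+O(N^{-1}).$$
By (9) and Lemma 3.1, $-\int(\chi_th-\chi j(u))\le\alpha$. The left side is linear in $\chi$, so it vanishes. Hence $h_t=-j(u)$, and $h$ is Lipschitz. For the entropy bound, apply Lemma 3.2 to $(1-2\kappa)\chi$ and let $\kappa\to0$. ∎

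The term (11) gives more than $\mathfrak m\ge0$: every sizable oscillation dissipates a definite amount. Section 4 rests on this.

**Proposition 3.3.** *Let $h$ be admissible. Every test in $\{t>0\}$ with positive margin satisfies*
$$\text{defect}\le C_1\delta(t_2-t_1)+C_\delta\,\mathfrak m(Y).\tag{12}$$
*For each $\varepsilon>0$ there are $k$ and $c_\varepsilon>0$, depending only on $\varepsilon$ and the model, with the following property. If a square $B$ of side $w$ is not $\varepsilon$-flat for $h$, and $B^*\subset\{t>0\}$, then*
$$\mathfrak m(B^*)\ge c_\varepsilon w.\tag{13}$$

*Proof.* Take $L$ large; now $\alpha=0$. In Lemma 3.2, let $\kappa\to0$ and let the support of $\chi$ shrink to $Y$. This shows that (11) is at most $\frac12\mathfrak m(Y)$.

Let $G$ be the soft maximum of the test at scale $N$. By (6) and (9) with $F=\gamma G$, for small $\gamma$ of both signs,
$$Q_{t_2}(G)-Q_{t_1}(G)=N\int_{t_1}^{t_2}Q_t(\mathcal LG)\,dt+o(N).$$
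Moreover $Q_t(G)/N\to M(t)$, and $Q_t(\beta)\to0$ because the margin is positive. Now (5), applied on $V'$, gives (12). Then (13) follows from Lemma 2.6(iii) by scaling. ∎

### 3.2. Proof of auxiliary results

*Proof of Lemma 3.1.* Let $\Lambda=(b,b+n]$. Let $\tilde Q_t$ be the law with density $\Gamma_\Lambda(f^2)$, where $f^2=Q_t/\nu$. We have
$$\|Q_t-\tilde Q_t\|_1\le2\|f^2-(\Gamma_\Lambda f)^2\|_{L^1(\nu)}\le4\|f-\Gamma_\Lambda f\|_{L^2(\nu)}.$$
For fixed $n$, this tends to zero on average over $(t,b)$, by (3) and (10).

The two laws agree on the sites $i\le b$. Hence $Q_t(|\mathsf p_b-\tilde{\mathsf p}_b|_1)\le\|Q_t-\tilde Q_t\|_1$. By Lemma A.3(ii), $\tilde{\mathsf p}_b$ is the conditional expectation of $\pi^R_{\eta^n}(\cdot|\mathsf w_b)$ given these sites, up to an error that vanishes as $n\to\infty$. By (8) and the continuity of $\pi_u$ in $u$, we may therefore replace $\mathsf p_b$ by $\pi^R_{u(t,x)}(\cdot|\mathsf w_b)$, where $b=\lfloor Nx\rfloor$.

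In the same way, Lemma A.3(i) and (8) show that $Q_t(\mathsf w_{\lfloor Nx\rfloor}=\mathsf w)$ converges to $\mu_{u(t,x)}(\mathsf w_0=\mathsf w)$ weakly-$*$ in $L^\infty(O_L)$. This proves the lemma. ∎

*Proof of Lemma 3.2.* We apply (9) on $[0,L]$ to
$$F:=\sum_i\varphi_i\ell_i,\qquad\varphi_i:=\kappa+\chi\big(t,\tfrac iN\big),\qquad\ell_i:=\log Q_t(\eta_i\mid\eta_{<i})+U(\eta_{i-r},\dots,\eta_i).$$
The term $U$ is omitted for the first $r$ sites of $V$.

*Step 1: time dependence.* Since $Q_t(\ell_i)$ is bounded, the boundary terms in (9) are $O(\kappa N)$. Also $Q_t(\partial_t\ell_i)=0$. The conditional expectation of $\ell_{b+1}$ given $\eta_{\le b}$ is a continuous function of $(\mathsf w_b,\mathsf p_b)$. By (19), its equilibrium mean is $\lambda u-s^*(\lambda)=s(u)$; this extends to $u\in\{0,K\}$ by continuity. Lemma 3.1 gives
$$\frac1N\int Q_t(\partial_tF)\,dt\to\int\chi_ts(u).$$

*Step 2: sites to the right of a transition.* Consider a transition $\eta\to\eta'$ in window $b$, from $a$ to $a'$. The terms $i\le b+r$ of $F$ do not change. The terms $i>b+R$ contribute to $e^{F(\eta')-F(\eta)}$ the factor
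$$\prod_{i>b+R}\Big(\frac{Q_t(\eta_i\mid\eta'_{<i})}{Q_t(\eta_i\mid\eta_{<i})}\Big)^{\varphi_i}.$$
By Hölder's inequality, the factor with index $i$ has conditional expectation at most $1$ given $\eta_{<i}$. For an upper bound we may thus drop these factors, starting from the right.

*Step 3: sites in the window.* For $r<k\le R$, put
$$\ell_k(\mathsf p,a):=\log\mathsf p(a_k|a_{<k})+U(a_{k-r},\dots,a_k),\qquad\Delta_k:=\ell_k(\mathsf p,a')-\ell_k(\mathsf p,a).$$
With the window energy $E$ of Lemma A.2,
$$\Delta:=\sum_k\Delta_k=\log\frac{\mathsf p(a')}{\mathsf p(a)}+E(a')-E(a).$$
By Step 2, $Q_t(e^{-F}\mathcal L_be^F)$ is at most the expectation, at $\mathsf p=\mathsf p_b$, of
$$\sum_{a,a'}c(a,a')\,\mathsf p(a)\Big(\exp\Big(\sum_k\varphi_{b+k}\Delta_k\Big)-1\Big).$$
The conditional probabilities enter here through the factors $\mathsf p(a_k|a_{<k})^{1-\varphi_{b+k}}\mathsf p(a'_k|a'_{<k})^{\varphi_{b+k}}$, with exponents in $[\kappa,1-\kappa]$. So the first two derivatives in the weights are bounded by $C_\kappa$, uniformly in $\mathsf p$. We expand around $\varphi_{b+k}=\varphi_b$ and use $e^{\varphi\Delta}-1\le\varphi(e^\Delta-1)$. This gives
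$$Q_t(e^{-F}\mathcal L_be^F)\le\varphi_bQ_t(A_b)+\frac1N\chi_x\big(t,\tfrac bN\big)\,Q_t\big(\Psi(\varphi_b,\mathsf p_b)\big)+O(N^{-2}),\tag{14}$$
where
$$\Psi(\varphi,\mathsf p):=\sum_{a,a'}c(a,a')\,\mathsf p(a)\,e^{\varphi\Delta}\sum_kk\Delta_k.$$
Each summand extends continuously by $0$ to the set where $\mathsf p(a)\mathsf p(a')=0$.

*Step 4: the entropy flux.* Let $\mathsf p=\pi_u^R(\cdot|\mathsf w)$ with $0<u<K$. By (19), $\Delta=0$ and
$$\sum_kk\Delta_k=\lambda\sum_kk(a_k'-a_k)-\sum_k\big(Y_k(\eta')-Y_k(\eta)\big),\qquad Y_k:=\log y_\lambda(\mathsf w_k).$$
By translation invariance, the equilibrium mean of $\Psi$ is $\lambda j(u)-\mu_u(\mathcal LY_0)$. This equals $\lambda j(u)$, since $\mu_u$ is invariant. For $u\in\{0,K\}$, the law $\mathsf p$ is a point mass and $\Psi=0$, in agreement with the limit of $\lambda j(u)$.

Summation by parts gives
$$\sum_b\varphi_bA_b=-\frac1N\sum_b\chi_x\big(t,\tfrac bN\big)g_b+O(\kappa)+o(1).$$
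By Lemma A.2, $q=\lambda j-\mu_u(g_0)$. Lemma 3.1 therefore yields
$$\limsup_{N\to\infty}\int Q_t(e^{-F}\mathcal Le^F)\,dt\le\int\chi_xq(u)+C\kappa.$$
Together with Step 1 and (9), this is the first claim.

For the second claim, let $t\in[t_1,t_2]$ and $b\in I$. Then $\varphi_i=\frac12$ for $b\le i\le\max V'$. In Step 2, drop only the factors with $i>\max V'$. By (2) on $V'$, what remains is exactly $\frac12Q_t(A_b)-D_b(Q_t')$. This is (14) with the additional term $-D_b(Q_t')$. ∎

## 4. A maximum principle

### 4.1. Proof of Theorem 1.5

Fix $u_*\in(0,K)$ with $j''(u_*)\ne0$. After reflecting space if necessary, we may assume $j''(u_*)>0$. Choose $\delta_0$ such that $j''>0$ on $[u_*-4\delta_0,u_*+4\delta_0]\subset(0,K)$.

**Proposition 4.1** (Maximum principle). *There is $\varepsilon_0\in(0,\delta_0)$, depending only on the model and on $u_*$, with the following property. Let $\mathcal I=[u_*-\varepsilon_0,u_*+\varepsilon_0]$. Let $h$ be admissible, with $u_0=h_x(0,\cdot)\in\mathcal I$ and $u_0=u_*$ outside a compact set. Then $u\in\mathcal I$ almost everywhere, and $h$ is the viscosity solution of (1).*

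*Proof of Theorem 1.5.* First let $u_0$ be as in Proposition 4.1. The functions with initial value $h_0$, $0\le h_x\le K$ and $|h_t|\le C_0$ form a compact set in the locally uniform topology. By Proposition 4.1, each element other than $\bar h$ has a neighborhood of exponentially small probability, uniformly in the initial state. Finitely many of these cover the complement of any given neighborhood of $\bar h$. Together with Lemma A.4(i), this gives the exponential bound. It holds uniformly over all initial heights that are sufficiently close to $h_0$ on a large interval.

In general, cover $\mathcal C$ by the interiors of finitely many intervals $\mathcal I$, and let $\varepsilon_*$ be a Lebesgue number of this cover. On any compact set there is $\rho>0$ such that $\bar u(t,\cdot)$ takes values in a single $\mathcal I$ on each spatial interval of length $\rho$. Outside such an interval, replace the configuration at time $t$ by one of density $u_*$. By Lemmas A.4(ii) and A.5, this affects neither the process nor $\bar h$ on the middle half of the interval during a time $c\rho$, up to exponentially small probability. The first part of the proof applies there. By the Markov property, finitely many such steps reach time $T$. ∎

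Proposition 4.1 requires two lemmas. The first is proved by a blow-up in the manner of Vasseur [Vas].

**Lemma 4.2** (Initial trace). *For admissible $h$ and every $L$,*
$$\lim_{\tau\to0}\frac1\tau\int_\tau^{2\tau}\int_{-L}^L|u-u_0|\,dx\,dt=0.$$

Since $s$ and $q$ are bounded, $\mathfrak m$ is finite on bounded sets, up to $t=0$. We call $t_0>0$ *regular* if, for every open interval $\Lambda$ with rational ends, $t\mapsto\mathfrak m((0,t]\times\Lambda)$ is differentiable at $t_0$. Denote the derivative by $d_\Lambda(t_0)$. Almost every time is regular. The *dissipation rate* at $z_0=(t_0,x_0)$ is
$$d(z_0):=\inf_{\Lambda\ni x_0}d_\Lambda(t_0).$$
An affine function $P$ *touches $h$ from above* at $z_0$ if $P(z_0)=h(z_0)$ and $h\le P+o(|z-z_0|)$. Touching from below is defined likewise.

Let $\Phi$ be a primitive of $\lambda\mapsto j(u(\lambda))$. For $v_-\ne v_+$ and $\lambda_\pm=s'(v_\pm)$, put
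$$\bar v(v_-,v_+):=\frac{s^*(\lambda_-)-s^*(\lambda_+)}{\lambda_--\lambda_+}.$$
This is the average of $u(\lambda)$ between $\lambda_+$ and $\lambda_-$.

**Lemma 4.3** (Points of small dissipation). *There is $c_0>0$, depending only on the model, $u_*$ and $\delta_0$, such that the following holds for all small $\varepsilon_0$. Let $h$ be admissible, $t_0$ regular and $d(z_0)<c_0$.*

*(i) If $P$ touches $h$ from below at $z_0$ and $P_x\in\mathcal I$, then $P_t=-j(P_x)$.*

*(ii) If $P$ touches $h$ from above at $z_0$, and $P_x=\bar v(v_-,v_+)$ with $v_->v_+$ in $\mathcal I$, then*
$$(\lambda_--\lambda_+)P_t+\Phi(\lambda_-)-\Phi(\lambda_+)\ge-d(z_0).$$

We now compare $u$ with step functions whose jumps may move. This follows the method of relative entropy with shifts of Leger [Le] and of Krupa and Vasseur [KV].

*Proof of Proposition 4.1.* Write $s(u|v)=s(u)-s(v)-s'(v)(u-v)$. The flux of the entropy $s(\cdot|u_*)$ is bounded in modulus by a multiple of $s(\cdot|u_*)$. Integrating $\mathfrak m\ge0$ over cones and using Lemma 4.2, we find that $u=u_*$ for $|x|\ge C(1+t)$.

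Fix states $v_0,\dots,v_m\in\mathcal I$ with $v_0=v_m=u_*$ and $|v_i-v_{i-1}|\le\varrho$. Put $\lambda_i=s'(v_i)$ and
$$\mathcal E(t):=\min_{x_1\le\dots\le x_m}\sum_{i=0}^m\int_{x_i}^{x_{i+1}}s\big(u(t,x)\,|\,v_i\big)\,dx,\qquad x_0=-\infty,\quad x_{m+1}=\infty.$$
The minimum is attained, because projecting the $x_i$ onto an interval outside which $u=u_*$ does not increase the sum. Up to an additive constant, $\mathcal E(t)=\int s(u|u_*)\,dx-\Theta(t)$, where
$$\Theta(t):=\max_{x_1\le\dots\le x_m}\sum_{i=1}^m\Big((\lambda_{i-1}-\lambda_i)\,h(t,x_i)-\big(s^*(\lambda_{i-1})-s^*(\lambda_i)\big)x_i\Big).$$
The function $\Theta$ is Lipschitz, and the derivative of $\int s(u|u_*)\,dx$ is $-\mathfrak m(dt\times\mathbb R)$. Let $d_{\mathbb R}$ be the density of the absolutely continuous part of this time marginal. We claim that
$$\Theta'(t)\ge-d_{\mathbb R}(t)-Cm\varrho^2\qquad\text{for almost every }t.\tag{15}$$

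Consider the maxima and minima of $h(t,x)-\bar v(v_i,v_k)x$ over compact intervals with rational ends. These are countably many Lipschitz functions of $t$. Let $t_0$ be a regular time at which all of them, $\Theta$ and $\mathfrak m((0,t]\times\mathbb R)$ are differentiable. At a local extremum of $h(t_0,x)-\bar v(v_i,v_k)x$, there is then a touching affine function $P$. Its slope $P_t$ is the derivative of the extremal value over a small interval.

Take optimal positions at time $t_0$, and group coinciding ones into clusters. Consider a cluster at the position $x_*$, with outer states $v_-$ on the left and $v_+$ on the right, and let $d=d(t_0,x_*)$. It contributes $0$ if $v_-=v_+$. Otherwise it contributes $(\lambda_--\lambda_+)(h-\bar v(v_-,v_+)x)$, and this function of $x$ has a local maximum at $x_*$. For $t>t_0$, we move the cluster as a whole to its best position in a small interval. We show that its contribution then changes at a rate of at least
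$$-d-\big(\Phi(\lambda_-)-\Phi(\lambda_+)\big)-C\varrho^2.\tag{16}$$

- If $d\ge c_0$, then both the rate and $\Phi(\lambda_-)-\Phi(\lambda_+)$ are $O(\varepsilon_0)$. So (16) holds once $C\varepsilon_0\le c_0$.
- If $d<c_0$ and $v_->v_+$, then (16) follows from Lemma 4.3(ii).
- If $d<c_0$ and $v_-<v_+$, then by Lemma 4.3(i) the rate is $-(\lambda_--\lambda_+)j(\bar v(v_-,v_+))$. So (16) holds provided that $v_+-v_-\le\varrho$.

Suppose that in the last case $v_+-v_->\varrho$. Then the cluster contains a state $v$ with $v_-<v<v_+$. The part before this state may be moved to the left, and the part after it to the right. By optimality, $h(t_0,x)-px$ has a local minimum at $x_*$ for both $p=\bar v(v_-,v)$ and the larger value $p=\bar v(v,v_+)$. So two affine functions with different slopes touch $h$ from below, and so does their average. By Lemma 4.3(i), all three satisfy $P_t=-j(P_x)$. This contradicts the strict convexity of $j$ on $\mathcal I$.

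Sum (16) over the clusters. The rates $d$ add up to at most $d_{\mathbb R}(t_0)$, and the terms $\Phi$ telescope to zero. This proves (15). Thus $\mathcal E(t)-Cm\varrho^2t$ is essentially nonincreasing.

Given $\gamma>0$, choose a step function $v(x)\in\mathcal I$, equal to $u_*$ outside a compact set, with $\int s(u_0|v)\,dx\le\gamma$. Inserting intermediate states at its jumps gives a sequence as above, with $m\le C_\gamma/\varrho$. By Lemma 4.2, for almost every $t$,
$$\int\min_{v\in\mathcal I}s\big(u(t,x)\,|\,v\big)\,dx\le\mathcal E(t)\le\gamma+C_\gamma\varrho\,t.$$
Letting $\varrho\to0$ and then $\gamma\to0$ gives $u\in\mathcal I$.

On $\mathcal I$, both $j$ and $s$ are smooth and strictly convex. By Lemma A.5(ii) and Lemma 4.2, $u$ is the entropy solution. Since $h_t=-j(u)$, the function $h$ is the viscosity solution. ∎

### 4.2. Proof of auxiliary results

*Proof of Lemma 4.2.* As $\tau\to0$, the mass $\mathfrak m_\tau:=\mathfrak m((0,3\tau)\times(-L-1,L+1))$ tends to zero. By Vitali's covering lemma, for almost every $x_0$,
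$$\mathfrak m\big((0,\rho)\times(x_0-\rho,x_0+\rho)\big)=o(\rho).$$
Take such an $x_0$ at which $h_0$ is differentiable. Consider any limit of $\rho^{-1}(h(\rho t,x_0+\rho x)-h_0(x_0))$. By (12) and Lemma 2.6(i), it is a viscosity solution in $t>0$. Its initial value is $u_0(x_0)x$, so it is the plane with this slope.

Fix $\varepsilon$ and $\vartheta$, and take $k$ from Proposition 3.3. Tile the strip $\tau\le t<2\tau$ by squares $B$ of side $\tau/2k$. By the preceding paragraph and dominated convergence, the mean of $|u_B-u_0|$ over the part $|x|\le L$ of the strip tends to zero.

By (13), there are at most $C_\varepsilon\mathfrak m_\tau/w$ nonflat dyadic subsquares of side $w$. Their total area, over all $w$, is at most $C_\varepsilon\mathfrak m_\tau\tau=o(\tau)$. By Lemma 2.3, the mean of $|u-u_B|$ is at most $\vartheta+C_\vartheta\varepsilon+o(1)$. Let $\varepsilon\to0$ and then $\vartheta\to0$. ∎

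*Proof of Lemma 4.3.* Step 1 is the sublevel-set argument of De Lellis, Otto and Westdickenberg [DOW2]. The new difficulty is that $u$ may leave the region where $j$ is convex.

Constants in this proof may depend on $\delta_0$. Let $\varepsilon>0$ be small, depending on $\delta_0$. With the constants of Proposition 3.3, put $c_0=c_\varepsilon/4k$. Write $v=P_x$ and $d=d(z_0)$. Let $\sigma=-1$ in case (i) and $\sigma=1$ in case (ii).

*Step 1: a measure on $[0,K]$.* For small $\gamma>0$ define, in a neighborhood of $z_0$,
$$\chi:=\big(\theta-\sigma(P-h)-\gamma|z-z_0|\big)_+,\qquad\Omega:=\{\chi>0\}.$$
For small $\theta$, the set $\Omega$ contains the ball of radius $c\theta$ around $z_0$ and lies in the ball of radius $2\theta/\gamma$. On $\Omega$,
$$\chi_x=\sigma(u-v)+O(\gamma),\qquad\chi_t=-\sigma\big(j(u)+P_t\big)+O(\gamma).$$
We have $\int\nabla\chi=0$. Since $t_0$ is regular, we also have
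$$0\le\int\big(\chi_ts(u)+\chi_xq(u)\big)=\int\chi\,d\mathfrak m\le d\int\sup_x\chi\,dt+o(\theta^2)\le\frac d2\int|\chi_x|+o(\theta^2).$$
Let $\langle\cdot\rangle$ be a weak limit of the distribution of $u$ on $\Omega$, as first $\theta\to0$ and then $\gamma\to0$. Put
$$\mathcal B:=\operatorname{cov}(u,q)-\operatorname{cov}(j,s),\qquad m_1:=\langle(u-v)_+\rangle.$$
In the limit we obtain
$$\langle u\rangle=v,\qquad\langle j\rangle=-P_t,\qquad0\le\sigma\mathcal B\le d\,m_1.\tag{17}$$

*Step 2: far values are rare.* We claim that
$$\langle1_{|u-v|>3\delta_0}\rangle\le C\varepsilon\,y,\qquad y:=\langle1_{|u-v|\ge\delta_0}\rangle.\tag{18}$$
Subdivide dyadically the square $B_0$ with center $z_0$ and side $8\theta/\gamma$. Since $t_0$ is regular and $d<c_0$, estimate (13) shows that any fixed number of generations is $\varepsilon$-flat for small $\theta$. It also shows that there are at most $C_{\varepsilon,\gamma}\theta/w$ nonflat subsquares of side $w$. Hence the union $\mathcal N$ of all nonflat subsquares has area $o(\theta^2)$. Because $B_0$ is flat and $P$ touches $h$ at its center, $|u_{B_0}-v|\le C\varepsilon$.

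For almost every $z\in\Omega\setminus\mathcal N$ with $|u(z)-v|>3\delta_0$, there is a largest subsquare $B\ni z$ with $|u_B-v|\ge2\delta_0$. These squares are disjoint. They and their parents are flat, so $|u_B-v|\le2\delta_0+C\varepsilon$. Lemma 2.3, with $\vartheta=\delta_0/2$, gives
$$\big|\Omega\cap\{|u-v|>3\delta_0\}\big|\le C\varepsilon\sum_B|B|+o(\theta^2).$$

Each such $B$, of side $w$, contains a point of $\Omega$. By flatness, moving from this point by $w/2$ in a suitable spatial direction increases $\chi$ by at least $\delta_0w/2$. So $\Omega\cap3B$ contains a square $B'$ of side $c\delta_0w$. Again by flatness, $|u_{B'}-v|\ge\frac32\delta_0$. Hence $|u-v|\ge\delta_0$ on a fraction at least $\delta_0/2K$ of $B'$. Vitali's lemma, applied to the squares $3B$, now gives
$$\sum_B|B|\le C\big|\Omega\cap\{|u-v|\ge\delta_0\}\big|.$$
Dividing by $|\Omega|\ge c\theta^2$ and passing to the weak limits proves (18).

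*Step 3: a lower bound for $\mathcal B$.* Let $u,u'$ be independent with law $\langle\cdot\rangle$. Let $\hat j$ be the affine function that agrees with $j$ at $u'$ and $u$. Symmetrization, $q'=s'j'$ and integration by parts give
$$\mathcal B=E\big[(u-u')_+\,e\big],\qquad e:=\int_{u'}^u(\hat j-j)\,s''.$$
In case (i), put $e_0=0$. In case (ii), put
$$e_0:=1_{u'<v<u}\int_{v_+}^{v_-}(\hat j-j)\,s''.$$
Then $e$ is bounded and $|e_0|\le C\varepsilon_0$.

Suppose that $u'<u$ both lie within $3\delta_0$ of $v$. On this range $j$ is convex, so $\hat j-j$ is nonnegative on $[u',u]$ and nonpositive elsewhere. Hence $e\ge e_0$. If in addition $u-u'\ge\delta_0/2$, then $e-e_0\ge c$, provided $\varepsilon_0$ is small.

Since the mean is $v$, each of the events $\{u\le v+\delta_0/2\}$ and $\{u\ge v-\delta_0/2\}$ has probability at least $\delta_0/2K$. By (18), the separated pairs just described therefore have probability at least $cy$. Pairs with a value outside the range have probability at most $2C\varepsilon y$. For small $\varepsilon$, we conclude that
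$$\mathcal B\ge E\big[(u-u')_+\,e_0\big]+cy.$$

*Step 4: conclusion.* In case (i), we have $\mathcal B\le0$ by (17). Thus $y=0$, and strict convexity forces $\langle\cdot\rangle$ to be a point mass. Then (17) gives $P_t=-j(v)$.

In case (ii), put $\Xi:=\Phi(\lambda_-)-\Phi(\lambda_+)-(\lambda_--\lambda_+)j(v)$. By Jensen's inequality, $\Xi\ge0$. Since $v$ is the average of $u(\lambda)$,
$$e_0=1_{u'<v<u}\big[(\lambda_--\lambda_+)\big(\hat j(v)-j(v)\big)-\Xi\big].$$
Moreover,
$$(u-u')\big(\hat j(v)-j(v)\big)=(v-u')\big(j(u)-j(v)\big)+(u-v)\big(j(u')-j(v)\big).$$
The expectation of this expression on $\{u'<v<u\}$ is $m_1(\langle j\rangle-j(v))$. The expectation of $u-u'$ on the same event is at most $m_1$. Hence (17) gives
$$d\,m_1\ge\mathcal B\ge m_1\big[-(\lambda_--\lambda_+)P_t-\Phi(\lambda_-)+\Phi(\lambda_+)\big].$$
If $m_1>0$, this is the claim. If $m_1=0$, then $P_t=-j(v)$, and the claim follows from $\Xi\ge0$. ∎

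## Appendix: Standard facts

**Lemma A.1** (Gibbs measures). *For $0<u<K$, the measure $\mu_u$ is the stationary Markov chain of order $r$ with transition probabilities*
$$\pi_u(x|\mathsf w)=e^{\lambda x-U(\mathsf w,x)-s^*(\lambda)}\,\frac{y_\lambda(\mathsf w')}{y_\lambda(\mathsf w)},\tag{19}$$
*where $y_\lambda>0$ and $\mathsf w'$ consists of the last $r$ letters of $(\mathsf w,x)$. The kernel $\pi_u$, the marginals of $\mu_u$ and the flux $j$ extend analytically to $[0,K]$. One has $\pi_0(0|\mathsf w)=\pi_K(K|\mathsf w)=1$ and $j(0)=j(K)=0$. The function $s$ is continuous on $[0,K]$, with $s''>0$ in the interior and logarithmic singularities of $s'$ at the ends.*

*Proof.* In the interior, this is the Perron–Frobenius theorem for the transfer matrix with entries $e^{\lambda x-U(\mathsf w,x)}$ and right eigenvector $y_\lambda$. The matrix is a polynomial in $z=e^\lambda$. At $z=0$ it has exactly one nonzero eigenvalue, which is simple and has a positive right eigenvector. So all quantities are analytic in $z$ near $0$, and $u=cz+O(z^2)$ with $c>0$. The endpoint $K$ is symmetric. ∎

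**Lemma A.2** (Invariance). *With windows padded as in Section 2, put $E(a)=\sum_{k=r+1}^RU(a_{k-r},\dots,a_k)$ and*
$$A(a):=\sum_{a'}\Big(c(a',a)\,e^{E(a)-E(a')}-c(a,a')\Big),\qquad A_b:=A(\eta|_b).$$
*There is a function $g$ such that $A_b=g_{b+1}-g_b$, where $g_b=g(\eta_{b+1},\dots,\eta_{b+R-1})$. Every $\mu_u$ is invariant. Up to a constant, $q(u)=\lambda j(u)-\mu_u(g_0)$.*

*Proof.* A change of variables gives $\mu_u(\mathcal L_bF)=\mu_u(A_bF)$ for local $F$. Apply (A2) to the normalized indicators of two long words that agree on their first and last $R+r$ letters. By the Markov property, the sum of $A_b$ over the inner windows is the same for both words.

Compare a periodic word with one that vanishes away from its ends. Since $A(0,\dots,0)=0$, the sum of $A$ over every period is zero. So $A$ has zero sum on all cycles of the de Bruijn graph, which is strongly connected. Hence $A$ is a gradient.

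Invariance follows from $\mu_u(\mathcal LF)=\lim_n\mu_u\big((g_n-g_{-n})F\big)=0$. Finally, summation by parts gives
$$j(u)=\sum_kk\operatorname{cov}_{\mu_u}(A_0,\eta_k)=\sum_k\operatorname{cov}_{\mu_u}(g_0,\eta_k)=\frac d{d\lambda}\mu_u(g_0).$$
This implies the formula for $q$. ∎

**Lemma A.3** (Equivalence of ensembles). *Let $\Lambda$ be an interval of $n$ sites with mean spin $u$. Call $\eta$ $\xi$-regular on $\Lambda$ if, for every subinterval $\Lambda'$ and every $a\in S^R$,*
$$\Big|\#\{b\in\Lambda':\eta|_b=a\}-|\Lambda'|\,\mu_u(\eta|_0=a)\Big|\le\xi n.$$
*Condition the Gibbs measure on $u$ and on the spins outside $\Lambda$. As $n\to\infty$, uniformly in the conditioning:*

*(i) the probability of being $\xi$-regular tends to $1$;*

*(ii) the law of the first $R$ spins approaches $\pi_u^R(\cdot|\mathsf w)$, where $\mathsf w$ is the word of length $r$ preceding $\Lambda$.*

*Proof.* Let $u\in[\tau,K-\tau]$. The conditioned measure is the chain (19), started from $\mathsf w$ and conditioned on its sum and on the next $r$ spins $\mathsf w_+$. By the local limit theorem for finite Markov chains [N], this event has probability
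$$(1+o(1))\,\mu_u(\mathsf w_0=\mathsf w_+)\,\big(2\pi n\,(s^*)''(\lambda)\big)^{-1/2},$$
and the same holds given the first $R$ spins. The sum has span one because all words are allowed, and the underlying spectral estimates are uniform for $\lambda$ in compact sets. Bayes' formula gives (ii).

Without conditioning, irregularity has probability $O(1/n)$, by Chebyshev's inequality on a grid of subintervals. This gives (i).

For $u<\tau$, at most $\tau n$ spins are nonzero, so (i) holds if $\tau\ll\xi$. Exchanging two spins changes the energy by $O(1)$. Hence each spin is nonzero with probability $O(\tau)$, and (ii) holds up to $O(\tau)$. The case $u>K-\tau$ is symmetric. ∎

We construct the process from independent marked Poisson clocks, one for each window, of rate $\bar c=\max_a\sum_{a'}c(a,a')$.

**Lemma A.4** (Clock estimates). *Let $C_0=2\bar cKR^2$.*

*(i) Fix $k$ and $\xi>0$. For large $w$, in a box of side $2kw$,*
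$$|h_i(t)-h_i(t')|\le C_0|t-t'|+\xi w,$$
*outside an event of probability $e^{-cw}$ that is determined by the clocks meeting the box.*

*(ii) Suppose two processes have the same initial heights, windows and clocks within distance $m\ge C(1+t)$ of an interval. Then their heights agree on the interval up to time $t$, outside an event of probability $C(Ct/m)^{cm}$.*

*Proof.* Part (i) follows from Chernoff's bound for Poisson variables. In part (ii), a discrepancy requires a chain of at least $m/2R$ overlapping windows that ring in order. The expected number of such chains of length $l$ is at most $C(Ct)^l/l!$. ∎

**Lemma A.5** (Scalar conservation laws).

*(i) [CL, Kr, KR] For smooth $j$ and Lipschitz $h_0$, equation (1) has a unique Lipschitz viscosity solution. Its spatial derivative is the unique entropy solution, which obeys the maximum principle. Both propagate with finite speed.*

*(ii) [P, DOW2] Let a weak solution take values in a compact interval on which $j$ and $s$ are $C^2$, with $j''>0$ and $s''>0$. If $s(u)_t+q(u)_x\le0$, then $u$ satisfies all of Kruzhkov's entropy inequalities.*
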